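\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}

\title[The obstacle problem for the wave equation]{A variational approach to the obstacle problem for the wave equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

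\begin{document}

\begin{abstract}
We prove that the obstacle problem for the wave equation has a weak solution on every time interval in space dimensions two and three, for all data of finite energy and for arbitrarily rough obstacles. The solution satisfies the full variational inequality, so the contact force acts only where the obstacle is touched. It is constructed by a two time-scale minimizing movements scheme, in which the delay is chosen so that the approximation inherits the positivity of the wave propagator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

De Giorgi's \emph{minimizing movements} \cite{DG93} build a gradient flow from a sequence of minimization problems, and they accommodate constraints at no extra cost. Bene\v{s}ov\'a, Kampschulte and Schwarzacher \cite{BKS20} found a way to add inertia to this method. They replace the acceleration by a difference quotient of the velocity over a time $h$, solve the resulting \emph{time-delayed problem} by minimizing movements with a much smaller step $\tau$, and send first $\tau$ and then $h$ to zero.

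Here we apply this idea to the \emph{obstacle problem for the wave equation}, which describes a membrane vibrating above a rigid body. The question whether this problem has a solution goes back to J.-L.~Lions \cite{Lio69}. To the best of our knowledge it has remained open in every space dimension $d\geq2$. We answer it for $d=2$ and $d=3$.

The case of a string, $d=1$, has a rich theory. It begins with Amerio and Prouse \cite{AP75} and Schatzman \cite{Sch80}; see also \cite{BS83,Mar85,Kik09,FF20}. In higher dimensions there are three kinds of results. The first kind adds viscosity, as in \cite{JMNS92,BRSS17}, or as in \cite{CGK24}, where the scheme of \cite{BKS20} is applied to colliding viscoelastic solids. The second kind imposes the constraint only on the boundary \cite{LS84,Kim89}. The third kind is the closest to this paper. Bonafini, Novaga and Orlandi \cite{BNO19}, and the same authors with Le \cite{BLNO21}, use a variational time discretization to obtain functions that stay above the obstacle and are subject to a non-negative contact force. Their notion of solution does not require this force to vanish away from the contact set. That \emph{complementarity condition} is the real difficulty, and it is what we prove.

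The proof has three parts, which occupy one section each.
\begin{enumerate}
\item[Sec.~\ref{sec:delay}] \textbf{Minimizing movements with a distributed delay.} We average the difference quotient of \cite{BKS20} over exponentially distributed delays. For fixed $h$ this gives a parabolic obstacle problem, whose solutions satisfy the constraint and the complementarity condition exactly.
\item[Sec.~\ref{sec:lsc}] \textbf{Lower semicontinuity of the action.} With this choice of delay, the linear approximate equation has a non-negative propagator if $d\leq3$. We deduce that the action $\iint|\nabla u|^2-|\partial_tu|^2$, although indefinite, is weakly lower semicontinuous along supersolutions.
\item[Sec.~\ref{sec:full}] \textbf{The obstacle problem.} A localized form of this semicontinuity allows us to send $h\to0$ in the variational inequality. We also show that the semicontinuity is false in high dimensions.
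\end{enumerate}

\subsection{Setup}
Let $\Omega\subset\R^d$ be bounded and open, let $0<T<\infty$ and put $Q=(0,T)\times\Omega$. We are given an obstacle $\psi$, a load $f$ and a potential $W$; the classical problem has $W=0$. We look for a displacement $u$ and a contact force $\mu$ such that
\begin{align}
\partial_t^2u-\Delta u+W'(u)&=f+\mu&&\text{in }Q,\label{eq:wave}\\
u\geq\psi,\qquad\mu\geq0,\qquad(u-\psi)\mu&=0&&\text{in }Q,\label{eq:contact}\\
u|_{\partial\Omega}=0,\qquad u(0)=u_0,\qquad\partial_tu(0)&=u_1.\label{eq:data}
\end{align}
The obstacle enters only through the set $K\subset H^1_0(\Omega)$ of admissible displacements, the main example being $K=\{v:v\geq\psi\text{ a.e.}\}$. The potential energy is
\[
E(u)=\int_\Omega\tfrac12|\nabla u|^2+W(u)\,dx.
\]

\subsection{Main result}
Formally, \eqref{eq:contact} says that $u\in K$ and $\int\mu(v-u)\geq0$ for all $v\in K$. Since $\partial_tu$ jumps at impacts, we integrate by parts in time. Let
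\[
\cY=H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^1_0(\Omega))\subset C([0,T];L^2(\Omega)).
\]
For $y\in\cY$, the work of the contact force on $y$ up to time $t$ is
\begin{equation}\label{eq:R}
\begin{aligned}
\cR_t(y)&=\inner{\partial_tu(t)}{y(t)}-\inner{u_1}{y(0)}\\
&\quad+\int_0^t\inner{\nabla u}{\nabla y}-\inner{\partial_tu}{\partial_ty}+\inner{W'(u)-f}{y}\,ds.
\end{aligned}
\end{equation}

\begin{definition}[Weak solution]\label{def:weak}
A function $u\in L^\infty(0,T;H^1_0(\Omega))\cap W^{1,\infty}(0,T;L^2(\Omega))$ is a \emph{weak solution} of \eqref{eq:wave}--\eqref{eq:data} if $u(0)=u_0$, if $u(t)\in K$ for all $t$, and if for all $t$ outside a null set
\begin{equation}\label{eq:VI}
\cR_t(v-u)\geq0\qquad\text{for all }v\in\cY\text{ with }v(s)\in K\text{ for a.e. }s.
\end{equation}
\end{definition}

\begin{theorem}[Existence of weak solutions]\label{thm:main}
Let $d\leq3$, and let $K$ and $W$ satisfy Assumptions~\ref{ass:K} and~\ref{ass:W} below. For all $u_0\in K$, $u_1\in L^2(\Omega)$ and $f\in L^2(Q)$ there is a weak solution of \eqref{eq:wave}--\eqref{eq:data}. For almost every $t$ it satisfies the energy inequality
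\begin{equation}\label{eq:energy}
E(u(t))+\tfrac12\norm{\partial_tu(t)}^2\leq E(u_0)+\tfrac12\norm{u_1}^2+\int_0^t\inner{f}{\partial_tu}\,ds.
\end{equation}
\end{theorem}

If the obstacle is a Sobolev function, then \eqref{eq:VI} gives \eqref{eq:contact} in a pointwise sense.

\begin{corollary}[The contact force]\label{cor:force}
Let $K=\{v\in H^1_0(\Omega):v\geq\psi\text{ a.e.}\}$ with $\psi\in H^1(\Omega)$, and let $u$ be the solution from Theorem~\ref{thm:main}. Then $\mu=\partial_t^2u-\Delta u+W'(u)-f$ is a non-negative Radon measure on $Q$, and the quasi-continuous representative of $u-\psi\in H^1(Q)$ vanishes $\mu$-almost everywhere. Moreover, if $t_j\downarrow0$ are times at which \eqref{eq:VI} holds and $\partial_tu(t_j)\weakto q$ in $L^2(\Omega)$, then $q=u_1$ a.e.\ on $\{u_0>\psi\}$.
\end{corollary}

Let us explain where the difficulty lies. Approximate solutions $u_h$ with contact forces $\mu_h$ satisfy $\int\inner{\mu_h}{v}\,dt\geq\int\inner{\mu_h}{u_h}\,dt$. The left-hand side is linear in the approximation and converges. The right-hand side equals, up to terms that converge,
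\[
\iint|\nabla u_h|^2-|\partial_tu_h|^2\,dx\,dt,
\]
and here the kinetic energy has the wrong sign for lower semicontinuity. If $d=1$, then $u_h$ converges uniformly and the problem disappears. With a fixed viscosity, $\partial_tu_h$ converges strongly and it disappears as well. For an undamped membrane neither fact is available.

We proceed as follows. On a short interval $(a,b)$ we write $u_h=w_h+z_h$. Here $w_h$ starts from the state of $u_h$ at time $a$ and ignores the obstacle, and $z_h$ is the response to $\mu_h$. Positivity of the propagator gives $z_h\geq0$, so that $\inner{\mu_h}{z_h}\geq0$ and this term can be dropped. By Green's identity, the remaining term $\int_a^b\inner{\mu_h}{w_h}\,dt$ is essentially a sum of pairings of a velocity with a displacement, and such pairings are weakly continuous. Finally, for almost every $a$, the term that was dropped is worth only $o(b-a)$ for the limit function.

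\begin{remark}[Origin of the ingredients]
The two time-scales, and the derivation of the energy balance only after $\tau\to0$, are taken from \cite[Section~3]{BKS20}. In one dimension, comparison with the free wave is a basic tool in \cite{Sch80,BS83}. Proving positivity of a dissipative propagator by means of Bernstein functions is a known technique in linear viscoelasticity; see \cite[Chapter~4]{Pru93} and \cite{SH10}. The main new ingredient is the semicontinuity result, Theorem~\ref{thm:lsc}.
\end{remark}

\subsection{Restrictions on the constraint and the potential}

\begin{assumption}[Admissible set]\label{ass:K}
The set $K\subset H^1_0(\Omega)$ is non-empty and closed. If $v_1,v_2\in K$ and $w\in H^1_0(\Omega)$ satisfies $w\geq\min\{v_1,v_2\}$ a.e., then $w\in K$.
\end{assumption}

Such a set is convex, and hence weakly closed. It contains $v_1+y$ for every non-negative $y\in H^1_0(\Omega)$, and it contains $v_1+\theta(v_2-v_1)$ for every $\theta\in C_c^\infty(\Omega;[0,1])$. The assumption holds for $\{v\geq\psi\text{ a.e.}\}$ with any measurable $\psi$, as long as this set is not empty. It also holds for \emph{thin} obstacles, where the inequality is imposed on the trace of $v$ on a Lipschitz hypersurface in $\Omega$.

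\begin{assumption}[Potential]\label{ass:W}
The function $W\in C^1(\R)$ is non-negative and satisfies $|W'(s)|\leq C(1+|s|^3)$.
\end{assumption}

No convexity or semiconvexity of $W$ is needed. Since $d\leq3$, the map $u\mapsto W'(u)$ takes bounded subsets of $H^1_0(\Omega)$ to bounded subsets of $L^2(\Omega)$.

\subsection{Outlook and limitations}
\mbox{}

\noindent\textbf{Higher dimensions.} We do not settle the case $d\geq4$. Proposition~\ref{prop:high} shows that for large $d$ the sign of the contact force and the energy bound no longer imply semicontinuity of the action.

\noindent\textbf{Impact laws.} Definition~\ref{def:weak} does not prescribe a coefficient of restitution, so uniqueness cannot be expected. We do not decide whether there is a solution with equality in \eqref{eq:energy}.

\noindent\textbf{Two obstacles.} Our argument needs a contact force of one sign. It does not cover a membrane confined between two obstacles.

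\subsection{Notation}
We write $\norm{\cdot}$ for the spatial $L^2$ norm and $\inner{\cdot}{\cdot}$ both for the $L^2$ product and for the duality between $H^{-1}$ and $H^1_0$. The underlying domain is $\R^d$ in Section~\ref{sec:lsc} and $\Omega$ otherwise. We abbreviate $L^p(0,T;X)$ to $L^pX$, and similarly for $H^1X$. An element of $H^{-1}$ is called non-negative if it is non-negative on non-negative functions. Subsequences are not relabeled.

\section{Minimizing movements with a distributed delay}\label{sec:delay}

In \cite{BKS20} the acceleration is replaced by $h^{-1}(\partial_tu(t)-\partial_tu(t-h))$. We use instead
\[
\int_0^\infty\frac{\partial_tu(t)-\partial_tu(t-hs)}{h}\,e^{-s}\,ds=\frac{\partial_tu(t)-V(t)}{h},\qquad V(t)=\int_0^\infty\partial_tu(t-hs)e^{-s}\,ds,
\]
where $\partial_tu=u_1$ for negative times. The \emph{delayed velocity} $V$ is characterized by $V+h\partial_tV=\partial_tu$ and $V(0)=u_1$. In particular, the quotient above equals $\partial_tV$. Throughout this section, $h\in(0,1]$ is fixed and the hypotheses of Theorem~\ref{thm:main} are in force.

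\begin{definition}[Time-delayed solution]\label{def:delay}
A pair $(u,V)$ with $u\in L^\infty H^1_0\cap H^1L^2$ and $V\in H^1L^2$ is a \emph{time-delayed solution} if $u(0)=u_0$, $V(0)=u_1$, $u(t)\in K$ for all $t$,
\[
\partial_tu=V+h\partial_tV,
\]
and $\mu:=\partial_tV-\Delta u+W'(u)-f\in L^2H^{-1}$ satisfies, for almost every $t$,
\begin{equation}\label{eq:VIh}
\inner{\mu(t)}{v-u(t)}\geq0\qquad\text{for all }v\in K.
\end{equation}
\end{definition}

Choosing $v=u(t)+y$ with $y\geq0$ shows that $\mu(t)\geq0$.

\begin{theorem}[Existence of time-delayed solutions]\label{thm:delay}
A time-delayed solution exists. For all $t\in[0,T]$ it satisfies
\begin{equation}\label{eq:energyh}
E(u(t))+\tfrac12\norm{V(t)}^2+h\int_0^t\norm{\partial_tV}^2ds=E(u_0)+\tfrac12\norm{u_1}^2+\int_0^t\inner{f}{\partial_tu}\,ds.
\end{equation}
Moreover, with a constant $C$ independent of $h$,
\begin{equation}\label{eq:apriori}
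\sup_{t\in[0,T]}\big(\norm{u(t)}_{H^1}+\norm{V(t)}\big)+\sqrt h\,\norm{\partial_tV}_{L^2(Q)}\leq C.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:delay}}

\subsubsection*{Step 1: The discrete approximation}
Let $\tau=T/N\leq h$ and let $f^k$ be the mean of $f$ over $(k\tau,(k+1)\tau)$. Start from $u^0=u_0$ and $V^0=u_1$. Given $(u^k,V^k)$, let $u^{k+1}$ be a minimizer over $K$ of
\begin{equation}\label{eq:min}
u\mapsto E(u)+\frac{\tau}{2h}\norm{\frac{u-u^k}{\tau}-V^k}^2-\inner{f^k}{u-u^k}.
\end{equation}
A minimizer exists by the direct method. Then put
\[
e^k=\frac{u^{k+1}-u^k}{\tau}-V^k,\qquad V^{k+1}=V^k+\frac{\tau}{h}e^k.
\]
Comparing $u^{k+1}$ with the competitor $u^k$ gives
\[
E(u^{k+1})+\frac{\tau}{2h}\norm{e^k}^2\leq E(u^k)+\frac{\tau}{2h}\norm{V^k}^2+\tau\inner{f^k}{e^k+V^k}.
\]
Since $\tau\leq h$, we also have $\norm{V^{k+1}}^2\leq(1+\frac\tau h)\norm{V^k}^2+\frac{2\tau}h\norm{e^k}^2$. By Young's inequality, $X^k=E(u^k)+\frac1{16}\norm{V^k}^2$ therefore satisfies
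\[
X^{k+1}+\frac{\tau}{8h}\norm{e^k}^2\leq(1+C_h\tau)X^k+C_h\tau\norm{f^k}^2.
\]
The discrete Gronwall lemma bounds $\max_kX^k$ and $\sum_k\tau\norm{e^k}^2$ independently of $\tau$. These bounds still depend on $h$.

\subsubsection*{Step 2: The limit $\tau\to0$}
Define $\Phi$ on $L^2(\Omega)$ by $\Phi(v)=\frac12\norm{\nabla v}^2$ for $v\in K$ and $\Phi(v)=\infty$ otherwise. This functional is convex and lower semicontinuous. The relation $\xi\in\partial\Phi(u)$ means that $u\in K$ and $\inner{-\Delta u-\xi}{v-u}\geq0$ for all $v\in K$.

Let $\tilde u^\tau$ and $\tilde V^\tau$ be the piecewise affine interpolants. On $(k\tau,(k+1)\tau)$ set $u^\tau=u^{k+1}$, $V^\tau=V^k$ and $f^\tau=f^k$. The definition of $V^{k+1}$ and the first variation of \eqref{eq:min} on the convex set $K$ give
\[
\partial_t\tilde u^\tau=V^\tau+h\partial_t\tilde V^\tau,\qquad\xi^\tau:=f^\tau-W'(u^\tau)-\partial_t\tilde V^\tau\in\partial\Phi(u^\tau).
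\]
By Step 1, $\tilde u^\tau$ is bounded in $L^\infty H^1_0\cap H^1L^2$ and $\tilde V^\tau$ is bounded in $H^1L^2$. The differences $u^\tau-\tilde u^\tau$ and $V^\tau-\tilde V^\tau$ are $O(\tau)$ in $L^2(Q)$. Hence, along a subsequence, $\tilde u^\tau\to u$ in $C([0,T];L^2)$ and $\tilde V^\tau\weakto V$ in $H^1L^2$. The limits attain the initial data, and satisfy $u(t)\in K$ and $\partial_tu=V+h\partial_tV$.

The functions $W'(u^\tau)$ are bounded in $L^2(Q)$ and converge to $W'(u)$ in measure. Thus $\xi^\tau\weakto\xi:=f-W'(u)-\partial_tV$ in $L^2(Q)$. For all $v\in L^2(Q)$ we have
\[
\int_0^T\Phi(v)\,dt\geq\int_0^T\Phi(u^\tau)+\inner{\xi^\tau}{v-u^\tau}\,dt.
\]
This inequality passes to the limit, because $u^\tau\to u$ strongly in $L^2(Q)$. Hence $\xi(t)\in\partial\Phi(u(t))$ for almost every $t$, which is \eqref{eq:VIh}.

\subsubsection*{Step 3: The energy balance}
We use the following chain rule \cite[Lemme~3.3]{Bre73}. If $u\in H^1L^2$, $\xi\in L^2L^2$ and $\xi(t)\in\partial\Phi(u(t))$ a.e., then $\Phi(u(\cdot))$ is absolutely continuous on $[0,T]$ with derivative $\inner{\xi}{\partial_tu}$. In addition,
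\[
\frac{d}{dt}\int_\Omega W(u)\,dx=\inner{W'(u)}{\partial_tu},\qquad\inner{\partial_tV}{\partial_tu}=\frac{d}{dt}\frac12\norm V^2+h\norm{\partial_tV}^2.
\]
For the first identity, apply the scalar chain rule for almost every $x$ and note that $W'(u)\partial_tu\in L^1(Q)$. Together these three facts give \eqref{eq:energyh}. Finally,
\[
\inner f{\partial_tu}\leq\norm f^2+\tfrac12\norm V^2+\tfrac h2\norm{\partial_tV}^2,
\]
so \eqref{eq:apriori} follows from Gronwall's lemma. \qed

\section{Lower semicontinuity of the action}\label{sec:lsc}

In this section all functions are defined on the whole of $\R^d$, and no obstacle appears. The only information about the contact force is its sign.

\begin{theorem}[Lower semicontinuity along supersolutions]\label{thm:lsc}
Let $d\leq3$ and let $h_n\in(0,1]$ tend to zero. Let $U_n\in L^\infty H^1\cap H^1L^2$, $P_n\in H^1L^2$ and $g_n\in L^2L^2$ vanish outside a fixed ball in $\R^d$. Suppose that
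\[
\partial_tU_n=P_n+h_n\partial_tP_n,\qquad\nu_n:=\partial_tP_n-\Delta U_n-g_n\geq0\quad\text{for a.e. }t,
\]
and that
\begin{equation}\label{eq:bounds}
\sup_{t\in[0,T]}\big(\norm{U_n(t)}_{H^1}+\norm{P_n(t)}\big)+\sqrt{h_n}\,\norm{\partial_tP_n}_{L^2L^2}\leq C.
\end{equation}
Suppose further that $U_n\to U$ in $C([0,T];L^2)$, that $P_n(t)\weakto P(t)$ in $L^2$ for every $t\in[0,T]$, and that $g_n\weakto g$ in $L^2L^2$. Then $P=\partial_tU$ almost everywhere, and for every $t\in[0,T]$
\[
\liminf_{n\to\infty}\int_0^t\inner{\nu_n}{U_n}\,ds\geq\cA(t),
\]
where
\[
\cA(t):=\inner{P(t)}{U(t)}-\inner{P(0)}{U(0)}+\int_0^t\norm{\nabla U}^2-\norm{\partial_tU}^2-\inner gU\,ds.
\]
\end{theorem}

\subsection{Preliminary analysis}
For $a\in[0,T)$ and $h\in(0,1]$ we consider the linear time-delayed equation
\begin{equation}\label{eq:lin}
\partial_tw=R+h\partial_tR,\qquad\partial_tR-\Delta w=g\qquad\text{in }(a,T)\times\R^d.
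\end{equation}

\begin{lemma}[Linear a-priori estimate]\label{lem:lin}
Given $w(a)\in H^1$, $R(a)\in L^2$ and $g\in L^2(a,T;L^2)$, equation \eqref{eq:lin} has a solution with
\[
\sup_{t\in[a,T]}\big(\norm{w(t)}_{H^1}+\norm{R(t)}\big)+\sqrt h\,\norm{\partial_tR}_{L^2L^2}\leq C\big(\norm{w(a)}_{H^1}+\norm{R(a)}+\norm g_{L^2L^2}\big),
\]
where $C$ depends only on $T$.
\end{lemma}

\begin{proof}
After a Fourier transform in $x$, \eqref{eq:lin} is a linear system of two ordinary differential equations for each frequency $\xi$. Its solution satisfies
\[
\frac{d}{dt}\frac12\big(|\hat R|^2+|\xi|^2|\hat w|^2\big)+h|\partial_t\hat R|^2=\operatorname{Re}\Big(\hat g\,\overline{(\hat R+h\partial_t\hat R)}\Big).
\]
Apply Young's inequality and Gronwall's lemma, and integrate in $\xi$. This bounds $\nabla w$, $R$ and $\sqrt h\,\partial_tR$. The bound for $w$ follows by integrating $\partial_tw$ in time.
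\end{proof}

The next lemma is the only place in this section where the dimension matters. It rests on two classical facts.

First, if $d\leq3$ and $r\geq0$, then the wave propagator $S(r)$, with symbol $\sin(r|\xi|)/|\xi|$, maps non-negative functions to non-negative functions. This is visible in the formulas of d'Alembert, Poisson and Kirchhoff.

Second, a smooth function $F$ on $(0,\infty)$ is called \emph{completely monotone} if $(-1)^jF^{(j)}\geq0$ for all $j\geq0$. By Bernstein's theorem, this holds if and only if $F$ is the Laplace transform of a non-negative measure on $[0,\infty)$. If $k>0$ and $k'$ is completely monotone, then $e^{-rk}$ is completely monotone for every $r\geq0$. Both statements are in \cite[Section~XIII.4]{Fel71}.

\begin{lemma}[Positivity]\label{lem:pos}
Let $d\leq3$. Let $z\in L^\infty(a,T;H^1)\cap H^1(a,T;L^2)$ and $Z\in H^1(a,T;L^2)$ satisfy $z(a)=Z(a)=0$ and
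\[
\partial_tz=Z+h\partial_tZ,\qquad\partial_tZ-\Delta z=\nu.
\]
If $\nu(t)$ is non-negative and supported in a fixed ball for almost every $t$, then $z\geq0$.
\end{lemma}

\begin{proof}
The system can be written as $\partial_tz=Z+h\Delta z+h\nu$, $\partial_tZ=\Delta z+\nu$. Accordingly, let $(G,H)(t,\xi)$ solve
\[
\partial_tG=H-h|\xi|^2G,\qquad\partial_tH=-|\xi|^2G,\qquad(G,H)(0,\xi)=(h,1).
\]
The quantity $H^2+|\xi|^2G^2$ is non-increasing in $t$, and therefore $|G(t,\xi)|\leq h+t(1+h|\xi|)^2$. Write $G(t)$ for the Fourier multiplier with symbol $G(t,\cdot)$. If $j\in C_c^\infty(\R^d)$ is a non-negative mollifier, then Duhamel's formula gives
\[
j*z(t)=\int_a^tG(t-s)\big(j*\nu(s)\big)\,ds.
\]
Each $j*\nu(s)$ is a non-negative test function. It thus suffices to show that the continuous function $\gamma(t)=\inner{G(t)\varphi_1}{\varphi_2}$ is non-negative whenever $\varphi_1,\varphi_2\in C_c^\infty(\R^d)$ are non-negative.

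Put $k(\lambda)=\lambda(1+h\lambda)^{-1/2}$. Taking the Laplace transform of the system for $(G,H)$, we find for $\lambda>0$ that
\[
\int_0^\infty e^{-\lambda t}G(t,\xi)\,dt=\frac{1+h\lambda}{\lambda^2+(1+h\lambda)|\xi|^2}=\frac1{k(\lambda)^2+|\xi|^2}=\int_0^\infty e^{-rk(\lambda)}\frac{\sin(r|\xi|)}{|\xi|}\,dr.
\]
By Fubini's theorem,
\begin{equation}\label{eq:subord}
\int_0^\infty e^{-\lambda t}\gamma(t)\,dt=\int_0^\infty e^{-rk(\lambda)}\inner{S(r)\varphi_1}{\varphi_2}\,dr.
\end{equation}
Here $0\leq\inner{S(r)\varphi_1}{\varphi_2}\leq Cr$. Moreover,
\[
k'(\lambda)=\tfrac12(1+h\lambda)^{-1/2}+\tfrac12(1+h\lambda)^{-3/2}
\]
is completely monotone. So each $e^{-rk}$ is the Laplace transform of a non-negative measure, and hence so is the right-hand side of \eqref{eq:subord}. Uniqueness of the Laplace transform gives $\gamma\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsc}}

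\subsubsection*{Step 1: The defect}
By \eqref{eq:bounds}, $\partial_tU_n-P_n\to0$ in $L^2L^2$. Hence $P=\partial_tU$ a.e., and $U\in L^\infty H^1\cap W^{1,\infty}L^2$. Fix the time for which the inequality is to be proved, and pass to a subsequence that realizes the lower limit. We may also assume that
\[
\norm{\nabla U_n}^2-\norm{P_n}^2\weakto^*\ell\qquad\text{in }L^\infty(0,T).
\]
For every $t\in[0,T]$, an integration by parts gives
\[
\int_0^t\inner{\nu_n}{U_n}ds=\Big[\inner{P_n}{U_n}\Big]_0^t+\int_0^t\norm{\nabla U_n}^2-\norm{P_n}^2-h_n\inner{P_n}{\partial_tP_n}-\inner{g_n}{U_n}\,ds.
\]
The term containing $h_n$ is $O(\sqrt{h_n})$. Thus the left-hand side converges to some $\Lambda(t)$, and
\[
\delta(t):=\cA(t)-\Lambda(t)=\int_0^t\norm{\nabla U}^2-\norm{\partial_tU}^2-\ell\,ds.
\]
The function $\delta$ is Lipschitz and $\delta(0)=0$. It therefore suffices to prove that $\delta'\leq0$ almost everywhere.

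\subsubsection*{Step 2: The comparison waves}
Fix $a\in[0,T)$. Let $(w_n,R_n)$ be the solution from Lemma~\ref{lem:lin} with $h=h_n$, right-hand side $g_n$ and data $(U_n(a),P_n(a))$. The pair $(U_n-w_n,P_n-R_n)$ satisfies the hypotheses of Lemma~\ref{lem:pos} with $\nu=\nu_n$. Hence $U_n\geq w_n$, and since $\nu_n\geq0$,
\begin{equation}\label{eq:drop}
\int_a^b\inner{\nu_n}{U_n}\,ds\geq\int_a^b\inner{\nu_n}{w_n}\,ds\qquad\text{for all }b\in(a,T].
\end{equation}

By Lemma~\ref{lem:lin}, $w_n$ is bounded in $L^\infty H^1\cap H^1L^2$ and $R_n$ is bounded in $L^\infty L^2$. Furthermore, $\partial_tR_n=\Delta w_n+g_n$ is bounded in $L^2H^{-1}$, and $\partial_tw_n-R_n\to0$ in $L^2L^2$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which
\begin{equation}\label{eq:wconv}
w_n\to w\ \text{ in }C([a,T];L^2_{\rm loc}),\qquad R_n(t)\weakto\partial_tw(t)\ \text{ in }L^2\text{ for all }t\in[a,T].
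\end{equation}
The limit is a finite energy solution of
\begin{equation}\label{eq:free}
\partial_t^2w-\Delta w=g,\qquad w(a)=U(a),\qquad\partial_tw(a)=P(a).
\end{equation}
This solution is unique, so \eqref{eq:wconv} holds for the whole sequence. It belongs to $C([a,T];H^1)\cap C^1([a,T];L^2)$, with a norm that is bounded independently of $a$. We put $z=U-w$.

\subsubsection*{Step 3: Green's identity}
Testing the equation for $w_n$ with $U_n$ gives $\inner{\nabla w_n}{\nabla U_n}=\inner{g_n-\partial_tR_n}{U_n}$. Hence
\[
\inner{\nu_n}{w_n}=\inner{\partial_tP_n}{w_n}-\inner{\partial_tR_n}{U_n}+\inner{g_n}{U_n-w_n}.
\]
We integrate by parts in time and insert $\partial_tw_n=R_n+h_n\partial_tR_n$ and $\partial_tU_n=P_n+h_n\partial_tP_n$. The boundary terms at $a$ cancel, and so do the two terms $\inner{P_n}{R_n}$. What remains is
\begin{align*}
\int_a^b\inner{\nu_n}{w_n}\,ds&=\inner{P_n(b)}{w_n(b)}-\inner{R_n(b)}{U_n(b)}+\int_a^b\inner{g_n}{U_n-w_n}\,ds\\
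&\quad+h_n\int_a^b\inner{R_n}{\partial_tP_n}-\inner{P_n}{\partial_tR_n}\,ds.
\end{align*}
The last line is $O(\sqrt{h_n})$. Each of the other terms lives on a fixed ball and pairs a weakly convergent factor with a strongly convergent one. Therefore \eqref{eq:drop} yields
\begin{equation}\label{eq:Sigma}
\Lambda(b)-\Lambda(a)\geq\Sigma:=\inner{P(b)}{w(b)}-\inner{\partial_tw(b)}{U(b)}+\int_a^b\inner gz\,ds.
\end{equation}

\subsubsection*{Step 4: Shrinking the interval}
We now test \eqref{eq:free} on $(a,b)$ with $U+z$, which belongs to $L^2H^1\cap H^1L^2$. Since $w=U-z$ and $z(a)=0$, we obtain
\begin{align*}
\int_a^b\norm{\nabla U}^2-\norm{\partial_tU}^2-\inner gU\,ds&=\int_a^b\norm{\nabla z}^2-\norm{\partial_tz}^2+\inner gz\,ds\\
&\quad-\inner{\partial_tw(b)}{U(b)+z(b)}+\inner{P(a)}{U(a)}.
\end{align*}
In terms of $\cA$ and $\Sigma$, this reads
\[
\cA(b)-\cA(a)=\Sigma+\inner{P(b)-\partial_tw(b)}{z(b)}+\int_a^b\norm{\nabla z}^2-\norm{\partial_tz}^2\,ds.
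\]
Subtract \eqref{eq:Sigma}. The norms of $P(b)$, $\partial_tw(b)$ and $\nabla z(s)$ are uniformly bounded, and $\norm{z(b)}\leq\int_a^b\norm{\partial_tz}\,ds$. Hence
\begin{equation}\label{eq:defect}
\delta(b)-\delta(a)\leq C\int_a^b\norm{\partial_tU-\partial_tw}+\norm{\nabla U-\nabla w}\,ds.
\end{equation}

Almost every $a$ is a point of differentiability of $\delta$ and a Lebesgue point of the $L^2$-valued map $s\mapsto(\partial_tU(s),\nabla U(s))$, with Lebesgue value $(P(a),\nabla U(a))$. The map $s\mapsto(\partial_tw(s),\nabla w(s))$ is continuous in $L^2$, takes the same value at $a$, and does not depend on $b$. For such $a$, the right-hand side of \eqref{eq:defect} is thus $o(b-a)$ as $b\downarrow a$. This proves $\delta'(a)\leq0$, and with it the theorem. \qed

\section{The obstacle problem}\label{sec:full}

We now combine the two previous sections.

\subsection{Proof of Theorem~\ref{thm:main}}

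\subsubsection*{Step 1: Existence of limits}
Let $(u_h,V_h)$ be the solutions from Theorem~\ref{thm:delay}, with contact forces $\mu_h$, and put $F_h=f-W'(u_h)$. By \eqref{eq:apriori}, $\partial_tu_h-V_h\to0$ in $L^2(Q)$. Along a sequence $h\to0$ we therefore have
\begin{gather*}
u_h\to u\ \text{ in }C([0,T];L^2),\qquad u_h(t)\weakto u(t)\ \text{ in }H^1_0\text{ for all }t,\\
V_h\weakto^*\partial_tu\ \text{ in }L^\infty L^2,\qquad F_h\weakto F:=f-W'(u)\ \text{ in }L^2(Q).
\end{gather*}
In particular, $u$ has the regularity required in Definition~\ref{def:weak}, $u(0)=u_0$, and $u(t)\in K$ for all $t$.

For $y\in\cY$ and $t\in[0,T]$,
\begin{equation}\label{eq:work}
\begin{aligned}
\int_0^t\inner{\mu_h}{y}\,ds&=\inner{V_h(t)}{y(t)}-\inner{u_1}{y(0)}\\
&\quad+\int_0^t\inner{\nabla u_h}{\nabla y}-\inner{V_h}{\partial_ty}-\inner{F_h}{y}\,ds.
\end{aligned}
\end{equation}
If $y\in C_c^\infty(\Omega)$ is non-negative and independent of time, then the left-hand side is non-decreasing in $t$ and bounded uniformly in $h$. We apply Helly's selection theorem to countably many such $y$ whose span is dense in $L^2(\Omega)$. Along a diagonal subsequence, \eqref{eq:work} then shows that
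\[
V_h(t)\weakto p(t)\quad\text{in }L^2(\Omega)\text{ for every }t\in[0,T].
\]
Clearly $p(0)=u_1$ and $p=\partial_tu$ a.e. From now on we use $p$ as the representative of $\partial_tu$, so that $\cR_t$ is defined for every $t$. Passing to the limit in \eqref{eq:work} gives
\begin{equation}\label{eq:linlimit}
\int_0^t\inner{\mu_h}{y}\,ds\to\cR_t(y)\qquad\text{for all }y\in\cY\text{ and }t\in[0,T].
\end{equation}
The energy inequality \eqref{eq:energy} follows from \eqref{eq:energyh} by weak lower semicontinuity.

\subsubsection*{Step 2: The localized variational inequality}
Fix $\chi\in C_c^\infty(\Omega;[0,1])$. We extend by zero the functions
\[
U_h=\chi u_h,\qquad P_h=\chi V_h,\qquad g_h=\chi F_h-2\nabla\chi\cdot\nabla u_h-u_h\Delta\chi.
\]
Then $\partial_tU_h=P_h+h\partial_tP_h$ and $\partial_tP_h-\Delta U_h-g_h=\chi\mu_h\geq0$. By \eqref{eq:apriori} and Step 1, Theorem~\ref{thm:lsc} applies with
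\[
U=\chi u,\qquad P=\chi p,\qquad g=\chi F-2\nabla\chi\cdot\nabla u-u\Delta\chi.
\]
An integration by parts shows that
\[
\int_\Omega|\nabla(\chi u)|^2+(2\nabla\chi\cdot\nabla u+u\Delta\chi)\chi u\,dx=\int_\Omega\nabla u\cdot\nabla(\chi^2u)\,dx.
\]
Hence $\cA(t)=\cR_t(\chi^2u)$, and the theorem states that
\begin{equation}\label{eq:quadlimit}
\liminf_{h\to0}\int_0^t\inner{\mu_h}{\chi^2u_h}\,ds\geq\cR_t(\chi^2u).
\end{equation}

Let $v\in\cY$ with $v(s)\in K$ for almost every $s$. By Assumption~\ref{ass:K}, the function $u_h+\chi^2(v-u_h)$ is admissible in \eqref{eq:VIh}. Thus
\[
\int_0^t\inner{\mu_h}{\chi^2v}\,ds\geq\int_0^t\inner{\mu_h}{\chi^2u_h}\,ds.
\]
Using \eqref{eq:linlimit} on the left and \eqref{eq:quadlimit} on the right, we conclude that
\begin{equation}\label{eq:local}
\cR_t\big(\chi^2(v-u)\big)\geq0\qquad\text{for every }t\in[0,T].
\end{equation}

\subsubsection*{Step 3: Removing the cut-off}
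Let $v$ be as above and put $y=v-u$. Choose $\tilde y_j\to y$ in $\cY$ such that each $\tilde y_j$ vanishes for $x$ outside a compact subset of $\Omega$. This is possible by mollification in time and the density of $C_c^\infty(\Omega)$ in $H^1_0(\Omega)$. Set
\[
y_j=\max\big\{\tilde y_j,\min\{y,0\}\big\}.
\]
Then $y_j$ vanishes wherever $\tilde y_j$ does. Taking maxima is continuous in $H^1(Q)$, so $y_j\to y$ in $\cY$. Moreover $u+y_j\geq\min\{u,v\}$, and hence $(u+y_j)(s)\in K$ for almost every $s$.

We apply \eqref{eq:local} to $u+y_j$, with a cut-off $\chi$ that equals one on the spatial support of $y_j$. This gives $\cR_t(y_j)\geq0$. Since $\cR_t$ is continuous on $\cY$, we obtain \eqref{eq:VI}. \qed

\subsection{Proof of Corollary~\ref{cor:force}}
Since $u\in H^1(Q)$, we have $\mu\in H^{-1}(Q)$. If $y\in H^1(Q)$ has compact support in $Q$, then $\cR_t(y)$ equals the duality pairing of $\mu$ with $y$ for $t$ close to $T$. The choice $v=u+y$ with $y\geq0$ shows that $\mu$ is a non-negative measure.

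A non-negative measure in $H^{-1}(Q)$ does not charge sets of capacity zero, and its pairing with $y\in H^1_0(Q)$ is the integral of the quasi-continuous representative of $y$; see \cite[Section~2.2]{FOT11}. For $\varphi\in C_c^\infty(Q;[0,1])$, the function $v=u-\varphi(u-\psi)$ is admissible in \eqref{eq:VI}. Therefore $\int\varphi(u-\psi)\,d\mu\leq0$. The integrand is non-negative quasi-everywhere, so $u=\psi$ holds $\mu$-a.e.

For the last claim, note that $\cR_{t_j}(y)\to\inner{q-u_1}{y(0)}$ for all $y\in\cY$. Non-negative $y$ give $q\geq u_1$. The choice $y=-\varphi(u-\psi)$ with $\varphi\in C_c^\infty(\Omega;[0,1])$ gives $\inner{q-u_1}{\varphi(u_0-\psi)}\leq0$. Hence $q=u_1$ a.e.\ on $\{u_0>\psi\}$. \qed

\subsection{Remarks}

\begin{remark}[On the choice of the delay]
For the sharp delay of \cite{BKS20}, the function $k$ in Lemma~\ref{lem:pos} would be given by $k(\lambda)^2=\lambda(1-e^{-h\lambda})/h$. Its derivative is not completely monotone. Otherwise we would have $k(\lambda)=\beta\lambda+\int_0^\infty(1-e^{-\lambda s})\,d\Pi(s)$ for $\operatorname{Re}\lambda\geq0$, with $\beta\geq0$ and a non-negative measure $\Pi$. The zero of $k$ at $2\pi i/h$ would force $\Pi$ to be concentrated on $h\mathbb N$ and $\beta$ to vanish. Then $k^2$ would have the period $2\pi i/h$, which it does not. This is why we distribute the delay.
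\end{remark}

Some restriction on the dimension is unavoidable in our approach. In high dimensions, semicontinuity of the action fails even for the wave operator itself.

\begin{proposition}[Failure of semicontinuity in high dimensions]\label{prop:high}
If $d$ is sufficiently large, there is a sequence $u_n$ that is bounded in $L^\infty(\R;H^1(\R^d))\cap W^{1,\infty}(\R;L^2(\R^d))$ and tends to zero in $L^\infty(\R;L^2(\R^d))$, such that $\partial_t^2u_n-\Delta u_n\geq0$ and
\[
\lim_{n\to\infty}\int_0^T\int_{\R^d}|\nabla u_n|^2-|\partial_tu_n|^2\,dx\,dt<0.
\]
\end{proposition}

\begin{proof}
Let $d\geq5$, $m=(d-2)/2$, $r=|x|$ and $s=\log r$, and let $\sigma$ be the area of the unit sphere. For a radial function $w=r^{-m}v(s)$ we have $-\Delta w=r^{-m-2}(m^2v-v'')$ and
\[
\int_{\R^d}|\nabla w|^2dx=\sigma\int_\R v'^2+m^2v^2\,ds,\qquad\int_{\R^d}w^2dx=\sigma\int_\R e^{2s}v^2\,ds.
\]
Fix $v_1\in C_c^\infty(\R)$, independent of $d$, with $\norm{v_1}_{L^2(\R)}=1$ and with support in the set where $\frac15\leq e^{2s}-1\leq\frac14$. Put
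\[
\eta=-v_1''-m^2(e^{2s}-1)v_1,
\]
and let $v_0\in H^2(\R)$ solve $m^2v_0-v_0''=|\eta|$. Define $w_i=r^{-m}v_i(\log r)$ for $i=0,1$. The function $w_0$ is constant near the origin and is a multiple of $r^{2-d}$ near infinity, so $w_0\in H^1(\R^d)$. The function $w=w_0+w_1\cos(mt)$ satisfies
\[
\partial_t^2w-\Delta w=r^{-m-2}\big(|\eta|+\eta\cos(mt)\big)\geq0.
\]
The mean of $\sigma^{-1}\int|\nabla w|^2-|\partial_tw|^2\,dx$ over one period is
\[
\int_\R v_0'^2+m^2v_0^2\,ds+\frac12\int_\R v_1'^2-m^2(e^{2s}-1)v_1^2\,ds\leq\frac{\norm\eta_{L^2}^2}{m^2}+\frac12\norm{v_1'}_{L^2}^2-\frac{m^2}{10}.
\]
Since $\norm\eta_{L^2}\leq\norm{v_1''}_{L^2}+m^2/4$, the right-hand side is at most $(\frac1{16}-\frac1{10})m^2+C$, with $C$ independent of $d$. This is negative for large $d$.

Now set $u_n(t,x)=n^mw(nt,nx)$. This scaling preserves the spatial $L^2$ norms of the first derivatives and the sign of $\partial_t^2w-\Delta w$, while it divides the $L^2$ norm of the function by $n$. The action of $u_n$ over $(0,T)$ converges to $\sigma T$ times the mean computed above.
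\end{proof}

Proposition~\ref{prop:high} limits the method only. It does not show that the obstacle problem is unsolvable in high dimensions.

\end{document}
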